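\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\let\eps=\varepsilon
\let\theta=\vartheta
\let\rho=\varrho
\let\phi=\varphi
\newcommand{\inn}{{\mathrm{in}}}
\newcommand{\out}{{\mathrm{out}}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Linear cuts in directed networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the flow-cut gap of the linear $k$-cut problem is
$(2+o(1))\ln\ln k$. This improves the known logarithmic approximation ratio
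and, under the Unique Games Conjecture, rules out a constant one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Unordered terminals}
A \emph{network} is a finite directed graph $G$ with nonnegative edge
weights $w(e)$ and a set of \emph{demands}, which are ordered pairs of distinct
vertices. A directed path is \emph{forbidden} if it leads from the first vertex
of a demand to the second. A \emph{cut} is a set of edges meeting all forbidden
paths, and $\tau(G)$ denotes the least weight of a cut. A \emph{fractional cut}
assigns lengths $\ell(e)\ge 0$ to the edges so that all forbidden paths have
length at least~$1$, and $\tau^*(G)$ denotes the minimum of
$\sum_e w(e)\ell(e)$ over all fractional cuts. This number is computable in
polynomial time, and by duality it is the largest total flow that can be sent
along forbidden paths subject to the capacities $w(e)$.

One always has $\tau^*(G)\le\tau(G)$, with equality if there is a single demand.
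For $r$ demands, Saks, Samorodnitsky, and Zosin~\cite{SSZ} showed that
$\tau(G)/\tau^*(G)$ can be arbitrarily close to $r$. Structured demands may
behave much better. In the \emph{directed multiway cut} problem they are all
ordered pairs from a set of $k$ terminals. Garg, Vazirani, and
Yannakakis~\cite{GVY} approximated this problem within a factor $O(\log k)$,
Naor and Zosin~\cite{NZ} reduced the factor to $2$, and Chekuri and
Madan~\cite{CM16} proved
\begin{equation}\label{eq:multiway}
	\tau(G)\le 2\tau^*(G)
\end{equation}
for any number of terminals.

\subsection{Ordered terminals}
In the \emph{linear $k$-cut problem} the terminals $s_1,\dots,s_k$ come in a
fixed order and the demands are the pairs $(s_j,s_i)$ with $i<j$. Erbacher,
Jaeger, Talele, and Teutsch~\cite{EJTT} studied it in connection with network
security. Under the name \emph{skew separator problem} its vertex version is the
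main subproblem in the fixed-parameter algorithm of Chen, Liu, Lu, O'Sullivan,
and Razgon~\cite{CLLOR} for directed feedback vertex sets.

\begin{dfn}
	For $k\ge 2$ the \emph{flow-cut gap} $\gamma(k)$ is the supremum of
	$\tau(G)/\tau^*(G)$ over all instances $G$ of the linear $k$-cut problem
	with $\tau(G)>0$.
\end{dfn}

It is convenient to describe cuts by \emph{labellings}, that is, by maps
$\phi\colon V(G)\to[k]$ with $\phi(s_i)=i$ for all $i$. An edge $uv$
\emph{descends} if $\phi(u)>\phi(v)$. The descending edges form a cut.
Conversely, given a cut $C$, label each vertex by the largest $i$ such that it
can be reached from $s_i$ in $G-C$, or by $1$ if there is no such $i$. Then only
edges of $C$ descend. Hence $\tau(G)$ is the least possible weight of the
descending edges of a labelling.

Given a fractional cut, choose $\rho\in(0,1)$ uniformly at random and reserve
the upper half of the labels for the vertices within distance $\rho$ from the
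upper half of the terminals. An edge $e$ leaves this set of vertices with
probability at most $\ell(e)$. Recursion on both parts gives the known estimate
\begin{equation}\label{eq:log}
	\gamma(k)\le\lceil\log_2k\rceil\,.
\end{equation}
B\'erczi, Chandrasekaran, Kir\'aly, and Madan~\cite{BCKM} determined the first
nontrivial value, $\gamma(3)=\sqrt2$. The works~\cite{EJTT,CM17,BCKM} leave open
whether there is an analogue of~\eqref{eq:multiway} for ordered terminals, and
whether linear cuts can be approximated within a constant factor at all. We know
of no earlier upper bound of smaller order than~\eqref{eq:log} and of no earlier
unbounded lower bound. It turns out that the gap is neither bounded nor
logarithmic.

\begin{thm}\label{thm:main}
	As $k\to\infty$,
	\[
		\gamma(k)=2\ln\ln k+O(\ln\ln\ln k)\,.
	\]
	Moreover, a randomised polynomial-time algorithm finds, in every instance $G$
	of the linear $k$-cut problem, a cut of expected weight at most
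	$(2+o(1))\ln\ln k\cdot\tau^*(G)$.
\end{thm}

The upper bound is proved in \S\ref{sec:search} and the lower bound in
\S\ref{sec:dyadic}. The latter takes its plan from the work of Reiher, R\"odl,
Sales, and Schacht~\cite{RRSS} on relative Tur\'an densities of monotone paths,
which builds on a construction of Arman, R\"odl, and Sales~\cite{ARS}. They give
every level of the dyadic subdivision of an interval the same weight, convert a
solution into a labelling, and show that no labelling performs well on average
over the levels. We do the same. Their averaging rests on a quadratic inequality
whose error term grows with the number of labels. Since we have exponentially
more labels than levels, we need a different graph on the dyadic intervals, and
we average by means of a covering lemma along each branch of the subdivision.

Together with a reduction of Chekuri and Madan~\cite{CM17},
Theorem~\ref{thm:main} shows that the algorithm is asymptotically optimal,
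including the constant $2$, if Khot's Unique Games Conjecture~\cite{Khot} holds.

\begin{cor}\label{cor:hard}
	Assume the Unique Games Conjecture. For every $\eps>0$ and every sufficiently
	large fixed $k$ it is NP-hard to approximate the linear $k$-cut problem within
	a factor of $(2-\eps)\ln\ln k$.
\end{cor}

The theorem also completes the classification of the bipartite demand patterns
with bounded gap. By a \emph{demand graph} we mean a bipartite graph $H$ whose
edges are directed from a class of \emph{sources} to a class of \emph{sinks}.
Let $\gamma(H)$ be the supremum of $\tau(G)/\tau^*(G)$ over the networks whose
demands form a copy of $H$. Let $t(H)$ be the largest $t$ for which $H$ has
edges $a_1b_1,\dots,a_tb_t$ such that $a_ib_j\notin E(H)$ whenever $i<j$. Such
configurations are called \emph{matching-extensions} in~\cite{CM17}, where it is
shown that the gap is bounded when $t(H)$ is. The converse is true as well.

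\begin{prop}\label{prop:demand}
	Every demand graph $H$ with $t=t(H)$ sufficiently large satisfies
	\[
		2\ln\ln t-O(\ln\ln\ln t)\le\gamma(H)\le t\,.
	\]
	In particular, $\gamma(H)$ is bounded on a class of demand graphs if and only
	if $t(H)$ is.
\end{prop}

Both consequences are deduced from Theorem~\ref{thm:main} in \S\ref{sec:demand}.

\section{Demand graphs}\label{sec:demand}

The \emph{half graph} $H_k$ has sources $a_1,\dots,a_{k-1}$, sinks
$b_1,\dots,b_{k-1}$, and the edges $a_jb_i$ with $i\le j$.

\begin{lemma}\label{lem:half}
	We have $\gamma(H_k)=\gamma(k)$, and the two underlying minimisation problems
	admit the same approximation ratios in polynomial time.
\end{lemma}

\begin{proof}
	To a network with ordered terminals $s_1,\dots,s_k$ add new vertices $a_i,b_i$
	and the edges $a_is_{i+1}$ and $s_ib_i$ for $i\in[k-1]$. In the other
	direction, to a network with demand graph $H_k$ add new terminals
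	$s_1,\dots,s_k$ and the edges $s_{i+1}a_i$ and $b_is_i$ for $i\in[k-1]$. Make
	each new edge heavier than all old edges together.

	In both cases every old forbidden path extends by two new edges to a new one,
	and every new forbidden path contains an old one. For the second construction
	this is seen by looking at two consecutive terminals on the path whose indices
	decrease. So a set of old edges is a cut after the change if and only if it
	was one before, and a cut using a new edge is worse than the set of all old
	edges. Thus $\tau$ and approximate solutions are preserved. Giving the new
	edges length zero shows that $\tau^*$ does not increase in either direction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
	Chekuri and Madan~\cite{CM17} proved that, under the Unique Games Conjecture,
	for every fixed bipartite demand graph $H$ and every $\delta>0$ it is NP-hard
	to approximate the minimum cut in networks with demand graph $H$ within a
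	factor of $\gamma(H)-\delta$. Apply this to $H_k$ and use Lemma~\ref{lem:half}
	and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:demand}]
	The upper bound is due to Chekuri and Madan~\cite{CM17}; here is a short
	proof. Given a fractional cut, let $T_\rho(v)$ be the set of sinks adjacent in
	$H$ to some source $a$ with $\dist(a,v)\le\rho$. As $\rho$ grows, $T_\rho(v)$
	jumps at most $t$ times, for otherwise a new sink and a source responsible for
	it at each jump would contradict the definition of $t(H)$. Choose
	$\rho\in(0,1)$ uniformly and delete the edges $uv$ with
	$T_\rho(u)\not\subseteq T_\rho(v)$. They form a cut, since
	$b\in T_\rho(a)\setminus T_\rho(b)$ for every demand $ab$. As
	$T_\rho(u)\subseteq T_{\rho+\ell(uv)}(v)$, the edge $uv$ is deleted with
	probability at most $t\,\ell(uv)$.

	For the lower bound note that $\gamma(H')\le\gamma(H)$ for each induced
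	subgraph $H'$ of $H$, because superfluous terminals can be left isolated. Take
	$a_1b_1,\dots,a_tb_t$ as in the definition of $t(H)$. The $a_i$ are distinct,
	and so are the $b_i$. Colour a pair $i<j$ red if $a_jb_i\in E(H)$ and blue
	otherwise, and put $r=\lceil 2\ln\ln t\rceil$ and $q=\lfloor t^{1/r}\rfloor$.
	Since $\binom{q+r-2}{r-1}\le q^{r-1}\le t$, the Erd\H{o}s--Szekeres bound on
	Ramsey numbers~\cite{ES} provides a blue clique of order $r$ or a red clique
	of order $q$. In the first case $H$ has an induced matching with $r$ edges,
	and $\gamma(H)\ge r$ by the result of~\cite{SSZ} quoted in the introduction
	(heavy pendant edges make the $2r$ terminals distinct). In the second case $H$
	has an induced copy of $H_{q+1}$, whence
	\[
		\gamma(H)\ge\gamma(q+1)=2\ln\ln t-O(\ln\ln\ln t)\,.\qedhere
	\]
\end{proof}

Half graphs and matchings show that both bounds are asymptotically sharp.

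\section{Binary search}\label{sec:search}

Here we prove the upper bound and the algorithmic part of
Theorem~\ref{thm:main}. Every vertex will look for its label by a binary search
that stops as soon as a comparison is too close to call. An edge then runs a
risk only once, rather than once per round as in~\eqref{eq:log}. Memoryless
thresholds are familiar from graph decompositions~\cite{LS,Bar}, and paying only
for the round in which one stops resembles the sparse vector technique in
differential privacy (see~\cite{DR}).

Fix an instance $G$ with $k$ large and an optimal fractional cut $\ell$. For
every vertex $v$ put $F_0(v)=0$, $F_k(v)=1$, and
\[
	F_g(v)=\min\bigl\{1,\dist_\ell(\{s_{g+1},\dots,s_k\},v)\bigr\}
	\qquad\text{for } 1\le g<k\,.
\]
Then $F_0(v)\le\dots\le F_k(v)$, and $F_g(v)\le F_g(u)+\ell(uv)$ for every edge
$uv$. Furthermore, $F_g(s_i)$ equals $0$ for $g<i$ and $1$ for $g\ge i$. For
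$g\in[k]$ let $M_g(v)$ be the median of the three numbers
\[
	\tfrac12-F_g(v)\,,\qquad 0\,,\qquad \tfrac12-F_{g-1}(v)\,.
\]
The median is monotone and commutes with translations, so
\begin{equation}\label{eq:lip}
	M_g(u)-M_g(v)\le\ell(uv)\qquad\text{for every edge } uv\,.
\end{equation}

Set $d=\lfloor\log_2k\rfloor+1$ and $\lambda=2\ln(d\ln d)$, and let
$X_1,\dots,X_d$ be independent exponential random variables of rate $\lambda$,
shared by all vertices. A vertex $v$ starts with the interval $[1,k]$ of labels.
If it holds $[a,b]$ in round $j$, then it considers $g=\lfloor(a+b)/2\rfloor$ and
\begin{enumerate}
	\item[$\bullet$] \emph{moves right} to $[g+1,b]$ if $M_g(v)>X_j$,
	\item[$\bullet$] \emph{moves left} to $[a,g-1]$ if $M_g(v)<-X_j$,
	\item[$\bullet$] and otherwise \emph{stops} with $\phi(v)=g$.
\end{enumerate}
A move to the right requires $F_g(v)<\frac12$, and a move to the left requires
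$F_{g-1}(v)>\frac12$. Hence the inequalities $F_{a-1}(v)<\frac12<F_b(v)$ persist,
and the interval never becomes empty. Each move at least halves its size, so the
search stops within $d$ rounds.

\begin{lemma}\label{lem:edge}
	Every edge $uv$ satisfies $\mathbb P(\phi(u)>\phi(v))\le\lambda\,\ell(uv)$.
\end{lemma}

\begin{proof}
	Let $J$ be the last round which $u$ and $v$ both enter with the same interval.
	Fix $j$ and values of $X_1,\dots,X_{j-1}$ for which $J\ge j$. They determine
	the label $g$ considered in round $j$. Write $\alpha=M_g(u)$ and
	$\beta=M_g(v)$, and set $\mu=\min\{|\alpha|,|\beta|\}$ if $\alpha\beta>0$ and
	$\mu=0$ otherwise. The two vertices move in the same direction precisely when
	$X_j<\mu$. Thus $J=j$ is equivalent to $X_j\ge\mu$, and conditional on this
	event the density of $X_j$ is at most $\lambda$ everywhere.

	If $J=j$ and $\phi(u)>\phi(v)$, then either $u$ moves right in round $j$ and
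	$v$ does not, or $v$ moves left and $u$ does not. This means
	\[
		\beta\le X_j<\alpha\qquad\text{or}\qquad\beta<-X_j\le\alpha\,.
	\]
	By~\eqref{eq:lip} the nonnegative values of $X_j$ with this property form a
	set of measure at most $\ell(uv)$. So the probability of $\phi(u)>\phi(v)$,
	given $J=j$ and $X_1,\dots,X_{j-1}$, is at most $\lambda\,\ell(uv)$, and the
	lemma follows by averaging.
\end{proof}

Let $\mathcal E$ be the event that all $X_j$ are smaller than $\frac12$. Its
probability is at least $1-de^{-\lambda/2}=1-1/\ln d$. The number $M_g(s_i)$
equals $\frac12$, $0$, or $-\frac12$ according as $g<i$, $g=i$, or $g>i$.
Therefore $\mathcal E$ implies $\phi(s_i)=i$ for all $i$, so that $\phi$ is a
labelling. By Lemma~\ref{lem:edge}, the expected weight of the descending edges
conditional on $\mathcal E$ is at most
\begin{equation}\label{eq:upper}
	\frac{\lambda\,\tau^*(G)}{1-1/\ln d}
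	=\bigl(2\ln\ln k+2\ln\ln\ln k+O(1)\bigr)\tau^*(G)\,.
\end{equation}
The promised algorithm computes $\ell$, samples each $X_j$ conditional on
$X_j<\frac12$, and returns the descending edges.

\section{Dyadic networks}\label{sec:dyadic}

The averaging over the levels in our lower bound will be done by the following
covering lemma, a discrete relative of Riesz's rising sun lemma.

\begin{lemma}\label{lem:records}
	Let $L,D$ be positive integers, $c>0$, and $A\subseteq[L]$. Let
	$\theta\colon A\to\mathbb N$ satisfy $h<\theta(h)\le h+D$ for all $h\in A$.
	Suppose that $\theta(h')\ge\theta(h)$ holds for all $h,h'\in A$ with
	$0<h-h'\le\lceil c(\theta(h)-h)\rceil$. Then
	\[
		L-|A|\ge\frac{c}{1+c}(L-D)\,.
	\]
\end{lemma}

\begin{proof}
	We may assume $A\ne\varnothing$. Let $h_1<\dots<h_r$ be those elements of $A$
	at which $\theta$ is strictly larger than at all smaller elements of $A$, and
	put $\Delta_j=\theta(h_j)-h_j$. If $h\in A$ and $j$ is maximal with
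	$h_j\le h$, then $h<\theta(h)\le\theta(h_j)$. So the intervals
	$[h_j,\theta(h_j))$ cover $A$, and $|A|\le\Delta_1+\dots+\Delta_r$.

	By hypothesis none of the $\lceil c\Delta_j\rceil$ integers immediately below
	$h_j$ belongs to $A$. For $j\ge2$ these integers must therefore lie strictly
	between $h_{j-1}$ and $h_j$. Consequently,
	\[
		L-|A|\ge c(\Delta_2+\dots+\Delta_r)\ge c(|A|-D)\,,
	\]
	and it remains to add $c(L-|A|)$ to both sides.
\end{proof}

Adding isolated terminals shows that $\gamma(k)$ is nondecreasing. So it
suffices to treat $k=2^d$, where $d$ is large. We index the terminals and labels
by $Z=\{0,\dots,2^d-1\}$. For $z\in Z$ and $0\le t\le d$ let
\[
	I_t(z)=\bigl\{y\in Z\colon\lfloor y/2^t\rfloor=\lfloor z/2^t\rfloor\bigr\}
\]
be the dyadic interval of size $2^t$ containing $z$. These intervals grow with
$t$, and both of their endpoints are nondecreasing in $z$. Set
\[
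	m=\lceil\ln d\rceil\,,\qquad D=\lfloor d/m\rfloor\,,\qquad L=d-D\,.
\]
Define $u_1=m^2$ and $u_{i+1}=\lceil(1+1/m)u_i\rceil$, and let $N$ be the largest
index with $u_N\le D$. From $u_{i+1}\le(1+1/m+1/m^2)u_i$ we obtain
$D<u_{N+1}\le m^2e^{N(m+1)/m^2}$, and hence
\begin{equation}\label{eq:N}
	\frac Nm\ge\frac m{m+1}\ln\frac D{m^2}=\ln d-O(\ln\ln d)\,.
\end{equation}

The elements of $P=Z\times[L]$ are called \emph{points}, and the second
coordinate of a point is its \emph{level}. Thus all levels carry the same number
of points. With $p=(z,h)$ we associate the nested intervals
$I_{h+u_1}(z)\subseteq\dots\subseteq I_{h+u_N}(z)$ and list their endpoints as
$x_1(p)\le\dots\le x_{2N}(p)$. Explicitly,
\[
	x_{N+1-i}(p)=\min I_{h+u_i}(z)\qquad\text{and}\qquad
	x_{N+i}(p)=\max I_{h+u_i}(z)\qquad\text{for } i\in[N]\,.
\]
For points $p$ and $q$ we write
\[
	p\to q\qquad\text{if}\qquad
	x_i(p)\le x_{i+1}(q)\ \text{ for all } i\in[2N-1]\,.
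\]
This is a one-sided version of the adjacency in Kalton's interlacing
graphs~\cite{Kal}.

The network $G$ consists of the terminals $s_z$ with $z\in Z$, two vertices
$p^\inn$ and $p^\out$ for each point $p$, and the following edges:
\begin{enumerate}
	\item[$\bullet$] for each point $p$, a \emph{light} edge from $p^\inn$ to
	      $p^\out$;
	\item[$\bullet$] for each point $p$, \emph{heavy} edges from $s_{x_1(p)}$ to
	      $p^\inn$ and from $p^\out$ to $s_{x_{2N}(p)}$;
	\item[$\bullet$] for all distinct points with $p\to q$, a \emph{heavy} edge
	      from $p^\out$ to $q^\inn$.
\end{enumerate}
Light edges have weight $1$ and heavy edges have weight $|P|+1$.

\begin{lemma}\label{lem:frac}
	We have $\tau^*(G)\le|P|/(2N)$.
\end{lemma}

\begin{proof}
	Every forbidden path contains a path from some $s_a$ to some $s_b$ with $a>b$
	that has no terminal in its interior. Let $p_1\to\dots\to p_r$ be the points
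	whose light edges this subpath traverses. If $r\le 2N$, then
	\[
		a=x_1(p_1)\le x_2(p_2)\le\dots\le x_r(p_r)\le x_{2N}(p_r)=b\,,
	\]
	which is false. So length $1/(2N)$ on the light edges and length zero on the
	heavy edges is a fractional cut.
\end{proof}

Now fix a labelling $\phi\colon V(G)\to Z$ whose descending edges have weight
$\tau(G)$. Since the light edges form a cut, no heavy edge descends. Let $S$ be
the set of points whose light edge does not descend, so that
$\tau(G)=|P\setminus S|$. For $p\in S$ put $f(p)=\phi(p^\inn)$. Because of
$f(p)\le\phi(p^\out)$, the heavy edges guarantee
\begin{equation}\label{eq:range}
	x_1(p)\le f(p)\le x_{2N}(p)\qquad\text{for all } p\in S
\end{equation}
and
\begin{equation}\label{eq:mono}
	f(p)\le f(q)\qquad\text{for all } p,q\in S\text{ with } p\to q\,.
\end{equation}
For $(z,h)\in S$ we record the height at which $z$ is separated from the label
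of this point,
\[
	\theta(z,h)=\min\{t\colon f(z,h)\in I_t(z)\}\,.
\]
By~\eqref{eq:range} we have $\theta(z,h)\le h+u_N\le h+D$. A point $(z,h)\in S$
with $\theta(z,h)=t$ is called \emph{typical} if
\begin{enumerate}[label=\upshape({\itshape\alph*\,})]
	\item\label{it:a} $t>h+m^2-m$, and
	\item\label{it:b} the set
	      $W=\{y\in I_{t-1}(z)\colon (y,h)\in S\text{ and }\theta(y,h)=t\}$
	      contains an element to the left of $I_{t-3m}(z)$ and an element to the
	      right of $I_{t-3m}(z)$.
\end{enumerate}

\begin{lemma}\label{lem:typical}
	All but at most $2^{1-m}|P|$ points of $S$ are typical.
\end{lemma}

\begin{proof}
	Fix a level $h$ and a dyadic interval $I$ of size $2^{h+m^2}$. All points of
	$I\times\{h\}$ have the same sequence of endpoints, so any two of them are
	related by $\to$ in both directions. By~\eqref{eq:mono}, those belonging to
	$S$ share a common value $y$ of $f$. If such a point $(z,h)$
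	violates~\ref{it:a}, then $z\in I_{h+m^2-m}(y)$, which leaves at most
	$2^{-m}|I|$ possibilities. Altogether, at most $2^{-m}|P|$ points of $S$
	violate~\ref{it:a}.

	Next fix a level $h$, an integer $t$ with $h+m^2-m<t\le d$, and a dyadic
	interval $J$ of size $2^{t-1}$. The points $(z,h)\in S$ with $z\in J$ and
	$\theta(z,h)=t$ all have the same set $W$. Such a point violates~\ref{it:b}
	only if $z$ lies in $I_{t-3m}(\min W)$ or in $I_{t-3m}(\max W)$, which leaves
	at most $4\cdot8^{-m}|J|$ possibilities. Summing over $J$, $t$, and $h$ and
	using $d\le e^m$, we find at most $4d\,8^{-m}|P|\le 2^{-m}|P|$ further
	exceptions.
\end{proof}

The next lemma is the heart of the argument. The further the label of a typical
point is from its position, the more levels below it are forced to choose a
label at least as far away.

\begin{lemma}\label{lem:shadow}
	Let $(z,h)$ be typical and $t=\theta(z,h)$. If $(z,h')\in S$ and
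	\[
		0<h-h'\le\frac{t-h}m-3\,,
	\]
	then $\theta(z,h')\ge t$.
\end{lemma}

\begin{proof}
	The reflection $y\mapsto 2^d-1-y$ preserves dyadic intervals and reverses the
	relation $\to$. Applied to points and to the values of $f$, it
	preserves~\eqref{eq:range},~\eqref{eq:mono}, and typicality. So we may assume
	that $J=I_{t-1}(z)$ is the right half of $I_t(z)$.

	By~\ref{it:b} there is a point $q=(y,h)\in S$ with $y\in J$, $\theta(q)=t$, and
	\begin{equation}\label{eq:right}
		z<\min I_{t-3m}(y)\le y\,.
	\end{equation}
	Its value $f(q)$ lies in $I_t(z)\setminus J$, so $f(q)<\min J$. We shall
	verify that $p=(z,h')$ satisfies $p\to q$. Then~\eqref{eq:mono} yields
	$f(p)\le f(q)<\min J$, whence $f(p)\notin I_{t-1}(z)$ and $\theta(p)\ge t$.

	The relation $p\to q$ consists of the inequalities
	\begin{align}
		\min I_{h'+u_{i+1}}(z) & \le\min I_{h+u_i}(y)
		                       & & \text{for } i\in[N-1]\,,\label{eq:left}\\
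		\min I_{h'+u_1}(z)     & \le\max I_{h+u_1}(y)\,,\notag\\
		\max I_{h'+u_i}(z)     & \le\max I_{h+u_{i+1}}(y)
		                       & & \text{for } i\in[N-1]\,.\notag
	\end{align}
	The last two lines follow from $z<y$ and $h'<h$. As for~\eqref{eq:left},
	suppose first that $h+u_i\le t-3m$. Then~\eqref{eq:right} shows that the right
	side exceeds $z$, while the left side is at most $z$. Otherwise we have
	$u_i>t-h-3m$, and so
	\[
		u_{i+1}-u_i\ge\frac{u_i}m>\frac{t-h}m-3\ge h-h'\,.
	\]
	Thus $h'+u_{i+1}>h+u_i$, which together with $z<y$ gives~\eqref{eq:left}.
\end{proof}

\begin{lemma}\label{lem:int}
	We have $\tau(G)\ge\bigl(1/m-O(1/m^2)\bigr)|P|$.
\end{lemma}

\begin{proof}
	Put $c=1/m-8/m^2$. Fix $z\in Z$ and let $A$ be the set of levels $h$ for which
	$(z,h)$ is typical. For $h\in A$ the number $\Delta=\theta(z,h)-h$ satisfies
	$m^2/2\le\Delta\le D$, and therefore
	\[
		\lceil c\Delta\rceil\le\frac\Delta m-\frac{8\Delta}{m^2}+1
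		\le\frac\Delta m-3\,.
	\]
	By Lemma~\ref{lem:shadow}, the function $\theta(z,\cdot)$ meets the hypothesis
	of Lemma~\ref{lem:records}. Hence at least $\frac c{1+c}(L-D)$ of the $L$
	points $(z,h)$ are not typical. We sum over $z$ and subtract the exceptional
	points of $S$ counted in Lemma~\ref{lem:typical}. As $D/L\le 1/(m-1)$, this
	gives
	\[
		\frac{\tau(G)}{|P|}=\frac{|P\setminus S|}{|P|}
		\ge\frac c{1+c}\Bigl(1-\frac DL\Bigr)-2^{1-m}
		=\frac1m-O\Bigl(\frac1{m^2}\Bigr)\,.\qedhere
	\]
\end{proof}

Lemmas~\ref{lem:frac} and~\ref{lem:int} and the estimate~\eqref{eq:N} combine to
\[
	\gamma(2^d)\ge\frac{\tau(G)}{\tau^*(G)}
	\ge\frac{2N}m\Bigl(1-O\Bigl(\frac1m\Bigr)\Bigr)
	\ge 2\ln d-O(\ln\ln d)\,.
\]
In view of~\eqref{eq:upper}, Theorem~\ref{thm:main} is now established.

\section{Concluding remarks}

The networks of \S\ref{sec:dyadic} have only $O(k\log k)$ vertices. So the
largest gap among the instances with $n$ vertices and any number of ordered
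terminals is also $(2+o(1))\ln\ln n$. Our two bounds on $\gamma(k)$ differ in the
second-order term.

\begin{prob}
	Is $\gamma(k)=2\ln\ln k+O(1)$?
\end{prob}

One can view the search in \S\ref{sec:search} as watching about $\log_2k$ margins
in turn and having to stop, in a stable manner, when one of them becomes small.
Cohen, Lyu, Nelson, Sarl\'os, and Stemmer~\cite{CLNSS} proved that a similar
monitoring task requires logarithmic error under differential privacy. Their
result suggested the order of magnitude in Theorem~\ref{thm:main}, although our
proof does not use it.

For undirected networks, Chekuri and Madan~\cite{CM17} obtained a
$2$-approximation whenever the demands exclude an induced matching of fixed size.
Half graphs have no induced matching with two edges, so
Corollary~\ref{cor:hard} shows that no constant ratio is to be expected under
this hypothesis in the directed case. Up to twins and isolated vertices they are
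the only demand graphs with this property, which raises the following question.

\begin{prob}
	Fix $r\ge3$. Does every demand graph $H$ on $k$ vertices without an induced
	matching of size $r$ satisfy $\gamma(H)=O_r(\ln\ln k)$?
\end{prob}

Finally, a double logarithm also occurs in Seymour's bound
$O(\log n\log\log n)$ on the ratio between minimum and fractional feedback arc
sets of digraphs with $n$ vertices~\cite{Sey}. Our construction does not decide
whether it is needed there.

\end{document}
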